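\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\opname}[1]{\operatorname{\mathsf{#1}}}
\newcommand{\per}{\opname{per}}
\newcommand{\coh}{\opname{coh}}
\newcommand{\thick}{\opname{thick}}
\newcommand{\add}{\opname{add}}
\newcommand{\Hom}{\opname{Hom}}
\newcommand{\End}{\opname{End}}
\newcommand{\Ext}{\opname{Ext}}
\newcommand{\Tor}{\opname{Tor}}
\newcommand{\Corr}{\opname{Corr}}
\newcommand{\Spec}{\opname{Spec}}
\newcommand{\Supp}{\opname{Supp}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\gr}{\mathrm{gr}}
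\newcommand{\td}{\mathrm{td}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\newcommand{\IO}{I\Omega}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ten}{\otimes}
\newcommand{\lten}{\overset{\mathbb{L}}{\ten}}

\begin{document}

\title{Non-commutative resolutions and Hodge modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Hochschild--Kostant--Rosenberg theorem for all algebras of finite global dimension which are finite over a complex affine variety. Their Hochschild homology is a direct sum of Hodge cohomologies of intersection complexes with finite monodromy. Consequently, the intersection Du Bois complex $\IO^p$ of a variety with a non-commutative resolution has no cohomology in degrees above $p$. For a local complete intersection, this forces the singularities to be $k$-rational for every $k$ which the codimension of the singular locus allows. We also decide which cones over surfaces of negative Kodaira dimension have a non-commutative resolution.\\
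{\bf Keywords:} non-commutative resolution, relative singularity category, Hochschild homology, Hodge module, higher rational singularity\\
{\bf MSC 2020:} 14A22, 14B05, 16E40, 32S35
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $R$ be a finitely generated commutative $\C$-algebra and let $X=\Spec R$. We call an $R$-algebra $A$ \emph{regular} if it is finitely generated as an $R$-module and has finite global dimension. If $R$ is a domain, a \emph{non-commutative resolution} (NCR) of $R$ is a regular algebra $\End_R(M)$, where $M$ is a finitely generated faithful $R$-module \cite{DITV}. Kalck and Yang \cite{KY} showed that a presentation $R=eAe$, with $A$ regular and $e$ an idempotent, gives a description of the singularity category of $R$ in the style of a cluster category. It is obtained from the relative singularity category
\[
\Delta_e(A)=\per(A)/\thick(eA).
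\]
Two questions underlie this description. Which singularities admit such an algebra $A$? How much of $A$ is dictated by the geometry of $X$?

For a resolution by a smooth variety, the second question is answered on the level of cohomology by the decomposition theorem. We prove a version of it for regular algebras. By a \emph{pair} $(Z,L)$ we mean an irreducible closed subvariety $Z\subseteq X$ together with an irreducible $\Q$-local system $L$ with finite monodromy on a dense smooth open subset of $Z$. Let $I(Z,L)$ be its intersection complex, normalised so that $L$ sits in degree $0$. The graded pieces of the Hodge filtration on the de Rham complex of $I(Z,L)$ give bounded complexes $\IO^p(Z,L)$ of finitely generated $R$-modules (Section~\ref{s:hodge}). For $L=\Q$ we write $I_Z$ and $\IO^p_Z$. These are the \emph{intersection Du Bois complexes} of $Z$, see \cite{PSV}. If $Z$ is smooth, then $\IO^p_Z=\Omega^p_Z$.

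Our main result is proved in Section~\ref{s:main}.

\begin{theorem}\label{thm:main}
Let $A$ be a regular $R$-algebra. There is a finite family of pairs $(Z_\alpha,L_\alpha)$, possibly with repetitions, with the following properties.
\begin{itemize}
\item[(a)] For every $n\in\Z$ there is an isomorphism of $R$-modules
\[
\HH_n(A)\cong\bigoplus_\alpha\bigoplus_p H^{p-n}\bigl(\IO^p(Z_\alpha,L_\alpha)\bigr).
\]
\item[(b)] Each $Z_\alpha$ lies in the support of $A$. For every irreducible component $Z$ of this support, the pair $(Z,\Q)$ belongs to the family.
\item[(c)] Let $x\in X$. The stalk $H^i(I(Z_\alpha,L_\alpha))_x$ vanishes for odd $i$ and is a direct sum of copies of $\Q(-j)$ for $i=2j$. The sum of the dimensions of these stalks, over all $\alpha$ and $i$, is the number of simple $A$-modules supported at $x$.
\end{itemize}
\end{theorem}

An algebra has no Hochschild homology in negative degrees. So we obtain conditions on $X$ in which $A$ no longer appears (Corollary~\ref{cor:vanishing}).

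\begin{theorem}\label{thm:main-vanishing}
Assume that $R$ is a domain and has a faithful regular algebra, for example an NCR. Then
\[
H^q(\IO^p_X)=0\qquad\text{for all } q>p.
\]
Moreover, the local intersection cohomology of $X$ at every point vanishes in odd degrees and is pure of Tate type in even degrees.
\end{theorem}

The singularities of $X$ may be arbitrary, and no crepancy or Cohen--Macaulay condition is imposed on $A$. The case $p=0$ says that the normalisation of $X$ has rational singularities. Rationality was proved by Stafford and Van den Bergh \cite{SVdB} for homologically homogeneous algebras, and by Dao, Iyama, Takahashi and Vial \cite{DITV} for NCRs of normal surfaces and of certain graded rings.

Theorem~\ref{thm:main}(a) extends the computations for finite-dimensional algebras by Keller \cite{Keller98} and for Azumaya algebras and orbifolds by Tabuada and Van den Bergh \cite{TVdB15,TVdB18}. For quotients by reductive groups, P\u{a}durariu \cite{Padurariu} and P\u{a}durariu and Toda \cite{PT} related the periodic cyclic homology and topological K-theory of certain non-commutative resolutions to intersection cohomology. Buchweitz and Hille \cite{BH} used the absence of negative Hochschild homology to prove $H^q(\Omega^p)=0$ for $q>p$ on smooth varieties with a tilting object. Theorem~\ref{thm:main-vanishing} carries their observation over to singular varieties, where no derived equivalence with a resolution is available.

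The proof has two steps. We first decompose the diagonal bimodule of $A$, in the manner of Bloch and Srinivas \cite{BS}. This exhibits $A$, with rational coefficients, as a retract of a smooth variety $W$ which is projective over $X$. We then realise the resulting projector on the direct image of the constant Hodge module of $W$. The use of relative correspondences and of the algebra of self-extensions of a direct image follows \cite{CH} and \cite[Chapter~8]{CG}.

\smallskip
The last three sections contain the following applications.

\smallskip
(1) For isolated singularities, Hochschild homology sees nothing of an NCR except the number of its simple modules.

\begin{theorem*}[\ref{thm:isolated}]
Let $R$ be a domain and let $A=\End_R(M)$ be an NCR such that $M$ is locally free away from one point $x$. Then $\HH_n(A)\cong\bigoplus_pH^{p-n}(\IO^p_X)$ for $n>0$. For $n=0$ the same holds up to a direct summand $(R/\mathfrak m_x)^m$.
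\end{theorem*}

(2) The $k$-rational singularities of Friedman and Laza \cite{FL} form a hierarchy which starts with rational singularities for $k=0$. If a local complete intersection is $k$-rational, then its singular locus has codimension at least $2k+2$ \cite{CDM}. In the presence of an NCR this is the only restriction.

\begin{theorem*}[\ref{thm:lci}]
Let $X$ be an integral local complete intersection whose singular locus has codimension $c$. Assume that $R$ has a faithful regular algebra. Then $X$ has $k$-rational singularities if and only if $2k+2\leq c$.
\end{theorem*}

(3) Let $S$ be a smooth projective variety and $H$ an ample line bundle, and let $R=\bigoplus_{j\geq0}H^0(S,H^j)$. If $R$ has an NCR, then $H^q(S,\Omega^p_S\ten H^j)=0$ for all $q>p$ and $j\geq0$ (Corollary~\ref{cor:cone}). In one class of examples we prove a converse.

\begin{theorem*}[\ref{thm:ruled}]
Assume that $S$ is a surface of negative Kodaira dimension. Then $R$ has an NCR if and only if it has rational singularities.
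\end{theorem*}

We do not obtain a characterisation of all rings which have an NCR. Outside this class, the conditions of Theorem~\ref{thm:main-vanishing} are only shown to be necessary.

\subsubsection*{Notation}
Unadorned products and tensor products, as well as Hochschild homology, are taken over $\C$. Points are closed points. Smooth varieties are quasi-projective and may be disconnected. Modules are right modules unless we say otherwise. For $x\in X$, let $s_A(x)$ be the number of isomorphism classes of simple $A/\mathfrak m_xA$-modules. We write $\per$ for the dg category of perfect complexes.

\section{Hodge modules}\label{s:hodge}

In this section we recall what we need from Saito's theory \cite{Saito88,Saito90} and study the direct summands of a direct image.

\subsection{Graded de Rham complexes}\label{ss:de-rham}
Let $Y$ be a variety and let $M$ be an object of the bounded derived category of mixed Hodge modules on $Y$. Put
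\[
\Omega^p(M)=\gr^F_{-p}\DR(M)[p]\in\cd^b(\coh Y).
\]
We have $\Omega^p(M(j)[2j])=\Omega^{p+j}(M)[j]$, and $\Omega^p$ commutes with proper direct images \cite[2.3.7]{Saito88}. We denote the constant Hodge object by $\Q_Y$. If $Y$ is smooth, then $\Omega^p(\Q_Y)=\Omega^p_Y$.

Let $f\colon V\to W$ be a projective morphism of smooth connected varieties and put $\delta=\dim W-\dim V$. There are mutually dual morphisms
\[
f^*\colon\Q_W\to f_*\Q_V,\qquad f_!\colon f_*\Q_V\to\Q_W(\delta)[2\delta].
\]
On constructible complexes they are the usual pull-back and Gysin maps. Under $\Omega^p$ they give the pull-back of forms and its Grothendieck dual, by the compatibility with duality in \cite[2.4, 2.5]{Saito88}.

For a pair $(Z,L)$, we view $L$ as a variation of Hodge structure of type $(0,0)$. With $z=\dim Z$, put
\[
I(Z,L)=\IC(Z,L)[-z],\qquad \IO^p(Z,L)=\Omega^p(I(Z,L)).
\]
The complex $\IO^p(Z,L)$ is zero unless $0\leq p\leq z$, and it has no cohomology in negative degrees. If $\pi\colon Y\to Z$ is a resolution, then $\IO^0_Z\cong\R\pi_*\co_Y$. Self-duality of the intersection complex gives
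\begin{equation}\label{eq:duality}
\R\cHom(\IO^{z-p}_Z,\omega_Z^\bullet[-z])\cong\IO^p_Z.
\end{equation}
See \cite{KS,PSV} for these facts.

From now on we work on the affine scheme $X$, taken with its reduced structure when Hodge modules are concerned. Let $i_x$ be the inclusion of a point $x$. Define
\[
\sH_n(M)=\bigoplus_pH^{p-n}(\Omega^p(M)),\qquad
\sH(M)=\bigoplus_n\sH_n(M),\qquad
\sC_x(M)=\bigoplus_iH^i(i_x^!M).
\]
Then $\sH_n(M)$ is an $R$-module and $\sC_x(M)$ is a $\Z/2$-graded $\Q$-vector space. Neither changes when $M$ is replaced by $M(j)[2j]$.

Let $P$ be a simple Hodge module of weight $w$ with support $Z$. On a dense smooth open subset $U\subseteq Z$ it is given by a variation of Hodge structure $\mathcal V$ of weight $m=w-\dim Z$. Over $U$, the object $\Omega^p(P[-w])$ is the complex $\gr_F^p\mathcal V\to\Omega^1_U\ten\gr_F^{p-1}\mathcal V\to\cdots$, starting in degree $m-p$. So if $a$ is the least integer with $\gr_F^a\mathcal V\neq0$, then
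\begin{equation}\label{eq:lowest}
\Omega^a(P[-w])|_U=\gr_F^a\mathcal V\,[a-m].
\end{equation}
In particular, the $R$-module $\sH_{2a-m}(P[-w])$ has support $Z$.

\subsection{Summands of a direct image}\label{ss:summands}
Let $W$ be a smooth variety with a projective morphism $g\colon W\to X$, and put $M=g_*\Q_W$. By Saito's decomposition theorem there is a finite decomposition
\[
M\cong\bigoplus_{\alpha\in\Lambda}M_\alpha,\qquad M_\alpha=P_\alpha[-w_\alpha],
\]
where $P_\alpha$ is a simple Hodge module of weight $w_\alpha$. We fix one. The graded algebra
\[
\ce=\bigoplus_{j\in\Z}\Hom(M,M(j)[2j])
\]
acts $R$-linearly on each $\sH_n(M)$, and it acts on each $\sC_x(M)$. An element of degree $j$ is a matrix with entries in
\[
\Ext^{\,w_\alpha-w_\beta+2j}(P_\alpha,P_\beta(j)).
\]
Let $\n\subseteq\ce$ be the ideal spanned by the entries which lie in some $\Ext^i$ with $i>0$.

\begin{lemma}\label{lem:radical}
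\begin{itemize}
\item[(a)] The ideal $\n$ is nilpotent. The algebra $\ce/\n$ is a product of matrix algebras over division rings, with one factor for each class of the $P_\alpha$ up to Tate twist.
\item[(b)] Every idempotent of $\ce$ is conjugate to the projection onto $\bigoplus_{\alpha\in J}M_\alpha$ for some $J\subseteq\Lambda$.
\item[(c)] An element of $\ce$ which annihilates $\sH(M)$ belongs to $\n$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Extensions between perverse sheaves on $X$ vanish above degree $2\dim X$, and the category of mixed Hodge structures has cohomological dimension one. Hence $\Ext^i$ between Hodge modules vanishes for $i>2\dim X+1$, and $\n$ is nilpotent. If $P_\alpha\cong P_\beta(j)$, then $w_\alpha-w_\beta+2j=0$. So the description of $\ce/\n$ follows from Schur's lemma.

(b) This holds in $\ce/\n$ by (a). Units lift modulo a nilpotent ideal, and idempotents which agree modulo a nilpotent ideal are conjugate.

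(c) An element of degree $j$ shifts the index $p$ by $j$. So each matrix entry of each homogeneous component of the given element acts as zero. A non-zero entry in $\Ext^0$ is an isomorphism, and it cannot act as zero because $\sH(M_\alpha)\neq0$ by \eqref{eq:lowest}.
\end{proof}

\begin{lemma}\label{lem:finite-monodromy}
Assume that $\sH_n(M_\alpha)=0$ for all $n<0$. Then $M_\alpha\cong I(Z,L)(-a)[-2a]$ for a pair $(Z,L)$ and an integer $a$.
\end{lemma}
\begin{proof}
We use the notation of \eqref{eq:lowest} for $P=P_\alpha$. The assumption gives $m\leq2a$. By Hodge symmetry, the greatest $p$ with $\gr_F^p\mathcal V\neq0$ is $m-a$, so $a\leq m-a$. Therefore $m=2a$, and $L=\mathcal V(a)$ has type $(0,0)$. Its monodromy preserves a definite form, namely a polarisation. After shrinking $U$, the local system $L$ is a direct summand of $(R^mg_*\Q)|_U$, so its monodromy also preserves a lattice. Hence the monodromy is finite. Every local subsystem of $L$ is a subvariation, so $L$ is irreducible.
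\end{proof}

\section{Correspondences}\label{s:corr}

In this section we show that, with rational coefficients, every regular algebra is a retract of a smooth variety.

\subsection{The category of correspondences}\label{ss:corr}
We consider ringed spaces $\mathfrak a=(W,\ca)$ over $X$ of two kinds. Either $W$ is smooth and projective over $X$ and $\ca=\co_W$, or $W=X$ and $\ca$ is the sheaf of a regular $R$-algebra $A$. We denote them simply by $W$ and by $A$. In both cases every bounded complex of coherent $\ca$-modules is perfect. For $x\in X$, let $\per_x(\mathfrak a)\subseteq\per(\mathfrak a)$ consist of the complexes supported over $x$.

Let $\mathfrak b=(W',\cb)$ be a second such space. A \emph{kernel} from $\mathfrak a$ to $\mathfrak b$ is a bounded complex $K$ of coherent $\ca^{op}\boxtimes\cb$-modules on $W\times W'$ whose cohomology is set-theoretically supported on $W\times_XW'$. This support is proper over $W'$. So $K$ defines a quasi-functor
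\[
\per(\mathfrak a)\longrightarrow\per(\mathfrak b),\qquad N\longmapsto\R\mathrm{pr}_{W'*}(N\lten_{\ca}K),
\]
and it takes $\per_x(\mathfrak a)$ to $\per_x(\mathfrak b)$. Composition of these functors corresponds to convolution of kernels. A convolution is again a kernel: it is bounded because the middle algebra locally has finite global dimension, and it is coherent because the support is proper along the middle factor.

Let $\Corr(\mathfrak a,\mathfrak b)$ be the Grothendieck group of the triangulated category of kernels, tensored with $\Q$. These are the morphism spaces of a $\Q$-linear category $\Corr$. By d\'evissage, $\Corr(\mathfrak a,\mathfrak b)$ is the rational Grothendieck group of coherent $\ca^{op}\boxtimes_R\cb$-modules on $W\times_XW'$. In particular,
\[
\Corr(A,A)=G_0(A^{op}\ten_RA)_\Q,\qquad\Corr(W,W)=G_0(W\times_XW)_\Q.
\]
By resolution of singularities and induction on the dimension, the second space is spanned by the classes
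\begin{equation}\label{eq:generators}
[V]=[\R(u,v)_*\co_V],
\end{equation}
where $V$ is smooth and connected and $(u,v)\colon V\to W\times_XW$ is projective. The functor of this kernel is $\R v_*\mathbb Lu^*$.

\subsection{Decomposition of the diagonal}

\begin{proposition}\label{prop:retract}
Let $A$ be a regular $R$-algebra. There are a smooth variety $W$, projective over $X$, and morphisms $\sigma\colon A\to W$ and $\rho\colon W\to A$ in $\Corr$ such that $\rho\sigma=\mathrm{id}_A$.
\end{proposition}
\begin{proof}
Let $\mathcal J\subseteq\Corr(A,A)$ be the set of morphisms which factor through a smooth variety. It is a subspace, because we may form disjoint unions. We show by noetherian induction on the support that $[T]\in\mathcal J$ for every finitely generated module $T$ over $A^e=A^{op}\ten_RA$. The proposition is the case $T=A$.

Let $\p$ be a minimal prime of $\Supp T$, with residue field $\kappa$. Consider the category of finitely generated $A^e$-modules supported in $\Supp T$. Its quotient by the modules which vanish at $\p$ is the category of $A^e_\p$-modules of finite length. The modules which vanish at $\p$ have smaller support, so their classes lie in $\mathcal J$. By the localisation sequence for Grothendieck groups, it is enough to prove the following claim. For each simple $A^e_\p$-module $T'$, some non-zero multiple of $T'$ is the localisation of a kernel which is supported in $V(\p)$ and has class in $\mathcal J$.

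The module $T'$ is a bimodule over $A_\kappa=A\ten_R\kappa$, and it is killed on both sides by the radical of $A_\kappa$. Choose a finite field extension $\kappa'/\kappa$ which splits the semisimple quotient of $A_\kappa$. Then
\[
T'^{\,\oplus[\kappa':\kappa]}\cong T'\ten_\kappa\kappa'\cong\bigoplus_iF_i\ten_{\kappa'}G_i
\]
as $A_\kappa$-bimodules, where the $F_i$ are left and the $G_i$ are right $A_{\kappa'}$-modules of finite dimension. Let $W$ be a projective resolution of the normalisation of $V(\p)$ in $\kappa'$. Extend $F_i$ and $G_i$ to coherent left and right $\co_W\ten_RA$-modules $\mathcal F_i$ and $\mathcal G_i$. These are kernels from $A$ to $W$ and from $W$ to $A$, respectively. Their convolution is
\[
\R\Gamma(W,\mathcal F_i\lten_{\co_W}\mathcal G_i),
\]
which is supported in $V(\p)$. Since $W\times_X\Spec R_\p=\Spec\kappa'$, its localisation at $\p$ is $F_i\ten_{\kappa'}G_i$. Taking the sum over $i$ proves the claim.
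\end{proof}

Generically, the roles of $A$ and of the smooth variety can be exchanged.

\begin{lemma}\label{lem:generic}
Let $A$ be a regular $R$-algebra, $Z$ an irreducible component of $\Supp A$ and $Y\to Z$ a projective resolution. There is a morphism $\varphi\in\Corr(Y,Y)$ which factors through $A$ and has the form
\[
\varphi=r\cdot\mathrm{id}_Y+\sum_ir_i[V_i],
\]
where $r\neq0$ and each $V_i$ maps into a proper closed subset of $Z$.
\end{lemma}
\begin{proof}
Let $\p$ be the generic point of $Z$. The algebra $A_\p$ is artinian of finite global dimension. So
\[
\chi(G,F)=\sum_i(-1)^i\operatorname{length}_{R_\p}\Tor_i^{A_\p}(G,F)
\]
is a bi-additive function of a right module $G$ and a left module $F$ of finite length. It is non-zero for $G=F=A_\p$. Hence there are simple modules $G$ and $F$ with $r=\chi(G,F)\neq0$. They are vector spaces over the function field of $Y$. Extend them to coherent $\co_Y\ten_RA$-modules, and let $\varphi$ be the class of the resulting composite $Y\to A\to Y$. The only point of $Y\times_XY$ lying over $\p$ is the generic point of the diagonal, and the multiplicity of $\varphi$ at this point is $r$. So $\varphi-r\cdot\mathrm{id}_Y$ is a combination of classes of sheaves which vanish over $\p$.
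\end{proof}

\section{Hochschild homology and topological K-theory}

In this section we show that the action of a correspondence on these two invariants is induced by a morphism of Hodge complexes.

Both invariants are additive on triangles of bimodules, see \cite[Section~5]{Keller06} and \cite{Blanc}. Therefore
\[
\mathfrak a\longmapsto\HH_n(\per(\mathfrak a))\qquad\text{and}\qquad\mathfrak a\longmapsto\Ktop_n(\per_x(\mathfrak a))_\Q
\]
are functors on $\Corr$. The first one takes values in $R$-modules and $R$-linear maps, because the morphism spaces of $\Corr$ are spanned by bimodules on which $R$ acts centrally.

\subsection{Hochschild homology}
For a smooth variety $W$, put $\Omega_W=\bigoplus_p\Omega^p_W[p]$, with zero differential. By the Hochschild--Kostant--Rosenberg theorem, the Hochschild complexes of the categories $\per(U)$, for $U\subseteq W$ open, form a sheaf of commutative algebras which is quasi-isomorphic to $\Omega_W$ \cite{Keller98b,TV}. In particular,
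\[
\HH_n(\per(W))\cong\bigoplus_pH^{p-n}(W,\Omega^p_W),
\]
and inverse image functors induce the pull-back of forms. We normalise this isomorphism so that the class of a perfect complex is its Chern character. If $W$ is projective, then the functor $\R\Gamma\colon\per(W)\to\per(\C)$ induces the map
\begin{equation}\label{eq:HRR}
y\longmapsto\int_W\td(W)\,y,
\end{equation}
see \cite[Theorems~1 and~6]{Ramadoss}. We need a relative version of this formula for varieties which are not proper. For a morphism $v\colon V\to W$ of smooth varieties, put $t_v=\td(V)/v^*\td(W)$.

\begin{lemma}\label{lem:GRR}
Let $v\colon V\to W$ be a projective morphism of smooth connected varieties. Then $\R v_*$ induces the map $y\mapsto v_!(t_v\,y)$ on Hochschild homology.
\end{lemma}
\begin{proof}
Extend $v$ to a morphism $\bar v\colon\bar V\to\bar W$ of smooth projective compactifications. Since $v$ is proper, $\bar v^{-1}(W)=V$. For $U\subseteq\bar W$ open, the functors $\R\bar v_*\colon\per(\bar v^{-1}U)\to\per(U)$ are $\per(U)$-linear and commute with restriction. So they induce a morphism
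\[
\gamma\colon\R\bar v_*\Omega_{\bar V}\longrightarrow\Omega_{\bar W}
\]
in the derived category of $\Omega_{\bar W}$-modules. The exterior product identifies $\Omega_{\bar W}$ with the coinduced module $\cHom_\co(\Omega_{\bar W},\omega^\bullet_{\bar W})$. By adjunction and Grothendieck duality, the space of all such morphisms is therefore
\[
\Hom_\co(\R\bar v_*\Omega_{\bar V},\omega^\bullet_{\bar W})\cong\Hom_\co(\Omega_{\bar V},\omega^\bullet_{\bar V})\cong\bigoplus_jH^j(\bar V,\Omega^j_{\bar V}).
\]
Here a class $\tau$ corresponds to the morphism $\bar v_!(\tau\cdot{?})$. Let $\tau$ be the class of $\gamma$. Applying \eqref{eq:HRR} to $\bar V$ and to $\bar W$, we obtain
\[
\int_{\bar V}\td(\bar V)\,y=\int_{\bar W}\td(\bar W)\,\bar v_!(\tau y)=\int_{\bar V}\bar v^*\td(\bar W)\,\tau\,y
\]
for every class $y$ in the Hodge cohomology of $\bar V$. Hence $\tau=t_{\bar v}$ by Serre duality. Now take sections of $\gamma$ over $W$.
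\end{proof}

\subsection{Topological K-theory}\label{ss:ktop}
This subsection is needed only for part (c) of Theorem~\ref{thm:main}. Blanc's topological K-theory \cite{Blanc} is a localising invariant of dg categories, and it receives a natural map from algebraic K-theory. We use the following two properties.
\begin{itemize}
\item[(i)] A quasi-functor $\mathcal S\to\mathcal T$ induces an equivalence on $\Ktop$ provided that $K(\mathcal S\ten\per(U))\to K(\mathcal T\ten\per(U))$ is an equivalence for all smooth affine varieties $U$ \cite[Sections~3 and~4]{Blanc}.
\item[(ii)] For a smooth variety $W$, the spectrum $\Ktop(\per(W))$ is the complex K-theory of the space $W$. This identification is compatible with inverse images and with proper direct images \cite{Blanc,HLP}. By localisation, the same holds with supports in a closed subset.
\end{itemize}
Let $g\colon W\to X$ be projective with $W$ smooth, and let $W_x$ be the fibre over $x$. By (ii), the Chern character is an isomorphism of $\Z/2$-graded spaces
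\begin{equation}\label{eq:costalk}
\Ktop_*(\per_x(W))_\Q\cong H^*_{W_x}(W,\Q)=\sC_x(g_*\Q_W).
\end{equation}
By the Riemann--Roch theorem of \cite{BFM}, a direct image functor $\R v_*$ acts here too by $y\mapsto v_!(t_v\,y)$, and the classes which come from $K_0(\per_x(W))$ are combinations of classes of algebraic cycles on $W_x$.

\begin{lemma}\label{lem:devissage}
Let $A$ be a regular $R$-algebra. Then $\Ktop_1(\per_x(A))=0$, and $\Ktop_0(\per_x(A))$ is freely generated by the classes of the $s_A(x)$ simple modules supported at $x$.
\end{lemma}
\begin{proof}
Let $U$ be a smooth affine variety. The algebra $A\ten\co(U)$ is noetherian of finite global dimension. So $\per_x(A)\ten\per(U)$ is Morita equivalent to the bounded derived category of finitely generated $A\ten\co(U)$-modules killed by a power of $\mathfrak m_x$. Let $\bar A$ be the semisimple quotient of $A/\mathfrak m_xA$. By d\'evissage, the K-theory of this category is that of $\bar A\ten\co(U)$. Apply (i) to $\per(\bar A)\to\per_x(A)$.
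\end{proof}

\subsection{Lifting correspondences}
Keep the notation of Section~\ref{ss:summands}. We have identified $\HH_n(\per(W))$ with $\sH_n(M)$, and $\Ktop_*(\per_x(W))_\Q$ with $\sC_x(M)$. An element $\tilde\varphi\in\ce$ is called a \emph{lift} of $\varphi\in\Corr(W,W)$ if it acts in the same way as $\varphi$ on $\sH(M)$ and on $\sC_x(M)$ for all $x$.

\begin{proposition}\label{prop:lift}
Every element of $\Corr(W,W)$ has a lift. A class $[V]$ as in \eqref{eq:generators} has a lift whose homogeneous components factor through complexes supported on the image of $V$ in $X$.
\end{proposition}
\begin{proof}
It suffices to treat $[V]$. Put $h=gu=gv$ and $N=h_*\Q_V$. Represent $t_v$ by an algebraic cycle with rational coefficients. If $\iota$ is a resolution of a subvariety of $V$ of codimension $j$, then $\iota_!\iota^*$ induces a morphism $N\to N(j)[2j]$. On Hodge cohomology and on singular cohomology with supports, it acts as multiplication by the class of the subvariety. In this way $t_v$ gives an element $\tilde t$ of $\bigoplus_j\Hom(N,N(j)[2j])$. By Lemma~\ref{lem:GRR} and Section~\ref{ss:ktop}, the element $v_!\,\tilde t\,u^*$ of $\ce$ is a lift of $[V]$.
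\end{proof}

\section{The decomposition theorem}\label{s:main}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:main-vanishing}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $W$, $\sigma$ and $\rho$ as in Proposition~\ref{prop:retract}. We may add components to $W$, extending $\sigma$ and $\rho$ by zero. So we may assume that each irreducible component of $\Supp A$ has a resolution among the components of $W$. We use the notation of Section~\ref{ss:summands} for this $W$.

The element $\eta=\sigma\rho$ of $\Corr(W,W)$ is an idempotent, and
\begin{equation}\label{eq:images}
\HH_n(A)\cong\eta\,\sH_n(M),\qquad\Ktop_*(\per_x(A))_\Q\cong\eta\,\sC_x(M).
\end{equation}
Let $\tilde\eta$ be a lift of $\eta$. Then $\tilde\eta^2-\tilde\eta$ annihilates $\sH(M)$, so it is nilpotent by Lemma~\ref{lem:radical}. Hence there is a polynomial $f$ with $f(0)=0$ and $f(1)=1$ such that $\varepsilon=f(\tilde\eta)$ is an idempotent. This is again a lift of $\eta$. By Lemma~\ref{lem:radical}(b), we can write $\varepsilon=\theta\pi_J\theta^{-1}$, where $\theta$ is a unit of $\ce$ and $\pi_J$ is the projection onto $\bigoplus_{\alpha\in J}M_\alpha$.

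\smallskip
(a) From \eqref{eq:images} we get isomorphisms of $R$-modules
\[
\HH_n(A)\cong\bigoplus_{\alpha\in J}\sH_n(M_\alpha).
\]
The left hand side is zero for $n<0$. So by Lemma~\ref{lem:finite-monodromy}, for each $\alpha\in J$ there are a pair $(Z_\alpha,L_\alpha)$ and an integer $a_\alpha$ such that
\[
M_\alpha\cong I(Z_\alpha,L_\alpha)(-a_\alpha)[-2a_\alpha].
\]
This defines the family. The twist and shift do not affect $\sH_n$, and (a) follows.

\smallskip
(b) The module $\HH_*(A)$ is supported in $\Supp A$, while $\sH(M_\alpha)$ has support $Z_\alpha$ by \eqref{eq:lowest}. This gives the first assertion.

Let $Z$ be an irreducible component of $\Supp A$ and let $Y\subseteq W$ be the chosen resolution of $Z$. We regard the element $\varphi$ of Lemma~\ref{lem:generic} as an element of $\Corr(W,W)$. It factors through $A$, and $\mathrm{id}_A=\rho\eta\sigma$. So $\varphi=\varphi_1\eta\varphi_2$ with $\varphi_1,\varphi_2\in\Corr(W,W)$, and $\tilde\varphi_1\varepsilon\tilde\varphi_2$ is a lift of $\varphi$.

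By Proposition~\ref{prop:lift}, there is a second lift $r\pi_Y+\psi$. Here $\pi_Y$ is the projection onto the direct image of $\Q_Y$, and the components of $\psi$ factor through complexes supported in a proper closed subset of $Z$. Consider the simple factor of $\ce/\n$ which belongs to $\IC(Z,\Q)$. The image of $\psi$ in this factor is zero. The image of $\pi_Y$ is non-zero, because $I_Z$ is a direct summand of the direct image of $\Q_Y$. By Lemma~\ref{lem:radical}(c), the two lifts agree modulo $\n$. So $\varepsilon$, and hence $\pi_J$, has non-zero image in this factor. This means that $(Z_\alpha,L_\alpha)=(Z,\Q)$ for some $\alpha\in J$.

\smallskip
(c) Let $\mathrm{Hdg}_x\subseteq\sC_x(M)$ be the sum of the images of all morphisms of mixed Hodge structures $\Q(-j)\to H^{2j}(i_x^!M)$, for $j\in\Z$. It is an $\ce$-submodule, and it contains the classes of algebraic cycles on $W_x$. By Lemma~\ref{lem:devissage}, the space $\eta\,\sC_x(M)$ has dimension $s_A(x)$ and is spanned by the images under $\sigma$ of the classes of the simple modules. These come from $K_0(\per_x(W))_\Q$, so they lie in $\mathrm{Hdg}_x$. Therefore
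\[
\bigoplus_{\alpha\in J}\sC_x(M_\alpha)=\theta^{-1}\varepsilon\,\sC_x(M)
\]
has dimension $s_A(x)$ and is contained in $\mathrm{Hdg}_x$. This is the assertion of (c) for costalks in place of stalks.

Finally, let $I=I(Z_\alpha,L_\alpha)$ and $z=\dim Z_\alpha$. The Verdier dual of $I$ is $I(z)[2z]$. So $H^i(i_x^*I)\cong H^{2z-i}(i_x^!I)^\vee(-z)$, and the assertion for stalks follows.
\end{proof}

\begin{corollary}\label{cor:vanishing}
Let $A$ be a regular $R$-algebra and let $(Z_\alpha,L_\alpha)$ be as in Theorem~\ref{thm:main}.
\begin{itemize}
\item[(a)] We have $H^q(\IO^p(Z_\alpha,L_\alpha))=0$ for all $\alpha$ and all $q>p$.
\item[(b)] We have $\HH_n(A)=0$ for $n>\dim\Supp A$.
\item[(c)] Theorem~\ref{thm:main-vanishing} holds. Moreover, if $R$ is a domain and $A$ is faithful, then $s_A(x)\geq\sum_i\dim H^i(I_X)_x$ for all $x\in X$.
\end{itemize}
\end{corollary}
\begin{proof}
For (a), take $n=p-q<0$ in Theorem~\ref{thm:main}(a). For (b), note that $H^{p-n}(\IO^p(Z,L))\neq0$ implies $n\leq p\leq\dim Z$. For (c), the pair $(X,\Q)$ belongs to the family by Theorem~\ref{thm:main}(b), so we may apply (a) and Theorem~\ref{thm:main}(c) to it.
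\end{proof}

The bound in (b) does not involve the global dimension of $A$. For $R=\C$ it is the vanishing proved in \cite{Keller98}.

\section{Relative singularity categories}

In this section $R$ is a domain of dimension $d$. We determine the family of Theorem~\ref{thm:main} for isolated singularities and draw a consequence for $\Delta_e(A)$.

\begin{theorem}\label{thm:isolated}
Let $A=\End_R(M)$ be an NCR such that $M$ is locally free on $X\setminus\{x\}$. Put $m=s_A(x)-\sum_i\dim H^i(I_X)_x$. Then
\[
\HH_0(A)\cong(R/\mathfrak m_x)^m\oplus\bigoplus_pH^p(\IO^p_X),\qquad
\HH_n(A)\cong\bigoplus_pH^{p-n}(\IO^p_X)\quad(n>0).
\]
\end{theorem}
\begin{proof}
We have $s_A(y)=1$ for $y\neq x$. The family contains $(X,\Q)$, and $I_X$ has a non-zero stalk at every point. By Theorem~\ref{thm:main}(c), all other members of the family are equal to $(\{x\},\Q)$, and there are $m$ of them. Now apply Theorem~\ref{thm:main}(a).
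\end{proof}

For example, let $R=\C[x,y,z]^G$ be an isolated quotient singularity with $G\subset SL_3(\C)$, and let $A$ be the skew group algebra. Then $I_X=\Q_X$, and $m$ is the number of non-trivial irreducible representations of $G$. For the usual NCR of the conifold, which has two simple modules at the singular point, we get $m=0$.

\begin{corollary}
Let $A$ be a regular $R$-algebra with an idempotent $e$ such that $eAe=R$. There is a long exact sequence
\[
\cdots\to\HH_n(R)\to\bigoplus_{\alpha,p}H^{p-n}(\IO^p(Z_\alpha,L_\alpha))\to\HH_n(\Delta_e(A))\to\HH_{n-1}(R)\to\cdots,
\]
where $\Delta_e(A)$ is taken as a dg quotient. In particular, $\HH_n(\Delta_e(A))\cong\HH_{n-1}(R)$ for $n\geq d+2$, whatever the choice of $A$.
\end{corollary}
\begin{proof}
The subcategory $\thick(eA)$ is equivalent to $\per(R)$. Combine the localisation sequence for Hochschild homology \cite[Section~5]{Keller06} with Theorem~\ref{thm:main}(a) and Corollary~\ref{cor:vanishing}(b).
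\end{proof}

\section{Local complete intersections}

In this section we show that an NCR makes a local complete intersection as rational as its singular locus permits.

Assume that $X$ is an integral local complete intersection of dimension $d$, and let $k\geq0$. Let $\pi\colon Y\to X$ be a resolution which is an isomorphism over the smooth locus, such that the reduced preimage $D$ of the singular locus is a simple normal crossing divisor. Then $X$ has \emph{$k$-rational singularities} if the canonical morphism $\Omega^p_X\to\R\pi_*\Omega^p_Y(\log D)$ is an isomorphism for all $p\leq k$ \cite{FL}.

Embed $X$ in $V=\mathbb A^n$, with ideal sheaf $\mathcal I$ and codimension $r=n-d$. The local cohomology sheaf $N=\mathcal H^r_X(\co_V)$ underlies a mixed Hodge module. Its lowest weight piece is $N'=W_{n+r}N\cong\IC(X,\Q)(-r)$. Let $E_j\subseteq N$ be the subsheaf of sections killed by $\mathcal I^{j+1}$. This filtration is compatible with the order of differential operators. The quotient $E_j/E_{j-1}$ is the $j$-th symmetric power of the normal bundle of $X$, twisted by the determinant of this bundle. We have $F_jN'\subseteq E_j$ for all $j$, with equality on the smooth locus of $X$, and both sides vanish for $j<0$. We refer to \cite[Sections~1 and~2]{CDM} for this background and for the minimal exponent $\tilde\alpha(X)$.

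\begin{theorem}[{\cite[Theorems~1.1 and~1.4, Corollary~1.3]{CDM}}]\label{thm:CDM}
The following conditions are equivalent:
\begin{itemize}
\item[(i)] $X$ has $k$-rational singularities,
\item[(ii)] $F_kN'=E_k$,
\item[(iii)] $\tilde\alpha(X)>k+r$.
\end{itemize}
If they hold, then the singular locus has codimension at least $2k+2$ in $X$.
\end{theorem}

\begin{theorem}\label{thm:lci}
Let $c$ be the codimension of the singular locus in $X$. Assume that $R$ has a faithful regular algebra. Then $X$ has $k$-rational singularities if and only if $2k+2\leq c$.
\end{theorem}
\begin{proof}
The `only if' part is contained in Theorem~\ref{thm:CDM}. Assume that $2k+2\leq c$ and that $X$ is not $k$-rational. By Theorem~\ref{thm:CDM}, there is a least $j$ with $F_jN'\neq E_j$, and $0\leq j\leq k$. Put $Q=\omega_V\ten(E_j/F_jN')$. This is a non-zero coherent $\co_X$-module supported in the singular locus. By the minimality of $j$, there is a short exact sequence of complexes of $\co_X$-modules
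\[
0\longrightarrow\gr^F_{j-n}\DR(N')\longrightarrow\gr^E_{j-n}\DR(N)\longrightarrow Q\longrightarrow0,
\]
with $Q$ placed in degree $0$. The first term is
\[
\gr^F_{j-d}\DR(\IC(X,\Q))=\IO^{d-j}_X[j].
\]
The middle term, which we call $G$, has the component $\Omega^{n+i}_V\ten\gr^E_{j+i}N$ in degree $i\leq 0$. So it is a complex of vector bundles on $X$ in degrees $-j,\ldots,0$.

Apply $\R\cHom_X(?,\omega_X)$. By \eqref{eq:duality} we obtain a triangle
\[
\R\cHom_X(Q,\omega_X)\longrightarrow\cHom_X(G,\omega_X)\longrightarrow\IO^j_X[-j]\longrightarrow\R\cHom_X(Q,\omega_X)[1].
\]
The second term is concentrated in degrees $0,\ldots,j$. Hence
\[
H^q(\IO^j_X)\cong\Ext^{q+j+1}_R(Q,\omega_X)\qquad\text{for all }q\geq1.
\]
Let $c'$ be the codimension of the support of $Q$ in $X$. Since $X$ is Gorenstein, $\Ext^{c'}_R(Q,\omega_X)\neq0$. But $c'\geq c\geq2j+2$, so $q=c'-j-1$ satisfies $q>j$. This contradicts Theorem~\ref{thm:main-vanishing}.
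\end{proof}

\begin{corollary}\label{cor:exponent}
Let $X$ be a normal singular hypersurface which has an NCR. Then $\tilde\alpha(X)>\lfloor c/2\rfloor$.
\end{corollary}
\begin{proof}
Apply Theorems~\ref{thm:lci} and~\ref{thm:CDM} with $k=\lfloor c/2\rfloor-1$ and $r=1$.
\end{proof}

\begin{example}
Let $X\subset\mathbb A^6$ be defined by
\[
x_1^2+x_2^2+x_3^2+x_4^3+x_5^7+x_6^{43}=0.
\]
Its minimal exponent is the sum of the reciprocals of the exponents, which is $2-\frac1{1806}$. So $X$ has rational singularities. Its link is a topological sphere \cite{Brieskorn}, so $I_X=\Q_X$ and the condition on local intersection cohomology in Theorem~\ref{thm:main-vanishing} holds. But $c=5$, and $X$ has no NCR by Corollary~\ref{cor:exponent}. Thus the conditions with $p\geq1$ are not implied by rationality together with the topology of $X$.
\end{example}

\section{Cones}

In this section we translate Theorem~\ref{thm:main-vanishing} into a vanishing theorem on projective varieties, and we prove a converse for ruled surfaces.

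Let $S$ be a smooth connected projective variety of positive dimension and $H$ an ample line bundle. Let $R=\bigoplus_{j\geq0}H^0(S,H^j)$. The total space $Y$ of $H^{-1}$ is a resolution $\pi\colon Y\to X$, which contracts the zero section to the vertex.

\subsection{A vanishing theorem}

\begin{corollary}\label{cor:cone}
If $R$ has a faithful regular algebra, then $H^q(S,\Omega^p_S\ten H^j)=0$ for all $q>p$ and $j\geq0$.
\end{corollary}
\begin{proof}
The stalk of $I_X$ at the vertex is the primitive cohomology of $S$. By Theorem~\ref{thm:main-vanishing} and the hard Lefschetz theorem, $H^q(S,\Omega^p_S)=0$ for $p\neq q$. This settles the case $j=0$.

We have $\pi_*\Q_Y\cong I_X\oplus P$, where $P$ is supported at the vertex and its stalk is a direct summand of $H^*(S,\Q)$. So $P$ is a sum of objects $\Q(-a)[-2a]$, and $\sH_n(P)=0$ for $n\neq0$. Hence $H^q(Y,\Omega^p_Y)=0$ for $q>p$. For $j\geq1$, the part of degree $j$ of the direct image of $\Omega^p_Y$ on $S$ fits into an exact sequence
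\[
0\longrightarrow\Omega^p_S\ten H^j\longrightarrow(\Omega^p_Y)_j\longrightarrow\Omega^{p-1}_S\ten H^j\longrightarrow0.
\]
The assertion follows by induction on $p$.
\end{proof}

\subsection{Ruled surfaces}
We adapt to $Y$ the method of universal extensions by which Hille and Perling \cite{HP} construct tilting bundles on rational surfaces.

\begin{theorem}\label{thm:ruled}
Assume that $S$ is a surface of negative Kodaira dimension. Then $R$ has an NCR if and only if it has rational singularities. In this case there is an NCR $A$ with an idempotent $e$ such that $eAe=R$.
\end{theorem}
\begin{proof}
The `only if' part is the case $p=0$ of Theorem~\ref{thm:main-vanishing}. Assume that $R$ has rational singularities. Then $H^1(Y,\co_Y)=0$. In particular $H^1(S,\co_S)=0$, so $S$ is rational.

\smallskip
\emph{Step 1.} There are divisors $D_0=0,D_1,\ldots,D_t$ on $S$ with the following properties:
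\begin{itemize}
\item[(1)] the line bundles $\co(D_k)$ generate $\per(S)$;
\item[(2)] $H^2(S,\co(D_k-D_l)\ten H^j)=0$ for all $k,l$ and all $j\geq0$;
\item[(3)] for each $k\geq1$ there are $k'<k$ and an effective divisor $C_k\sim D_k-D_{k'}$ such that $H^1(C_k,\co(D_k-D_l))=0$ for all $l\leq k$.
\end{itemize}
On $\mathbb P^2$ take divisors of degrees $0,1,2$, and let $C_1$ and $C_2$ be lines. Otherwise $S$ is obtained from a Hirzebruch surface by a sequence of blow-ups. Let $E_1,\ldots,E_s$ be the total transforms of the exceptional curves, in the order in which they appear. Let $F$ be the pull-back of a general fibre. Let $G$ be the pull-back of a section which has non-negative self-intersection and avoids the centres. We take the sequence
\[
0,\ E_1,\ \ldots,\ E_s,\ F,\ G,\ G+F,
\]
with the curves $C_k$ equal to $E_1,\ldots,E_s,F,G,F$, respectively.

Then (1) follows from Orlov's formulas for projective bundles and blow-ups \cite{Orlov}. The divisor $F$ is nef, and $(K_S+D_l-D_k)\cdot F\leq-1$. This gives (2) by Serre duality. We check (3). On $E_k$, the bundles $\co(E_l)$ with $l<k$ are trivial, and $H^1(\co_{E_k}(E_k))=H^1(\co_{E_k})=0$. The other three curves are smooth and rational, and the bundles in question have degree at least $-1$ on them.

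Taking $l=k$ in (3) gives $H^1(\co_{C_k})=0$. So a line bundle on $C_k$ is determined by its degrees on the components \cite{Artin}. Since $H$ is ample, its restriction to $C_k$ is therefore the bundle of an effective Cartier divisor. It follows from (3) that
\begin{equation}\label{eq:curve}
H^1(C_k,\co(D_k-D_l)\ten H^j)=0\qquad\text{for all }l\leq k\text{ and }j\geq0.
\end{equation}

\smallskip
\emph{Step 2.} Let $\cl_k$ be the pull-back of $\co(D_k)$ to $Y$. The morphism $Y\to S$ is affine, so the $\cl_k$ generate $\per(Y)$. By (2), all $\Ext^i$ with $i\geq2$ vanish between iterated extensions of the $\cl_k$. We construct by induction vector bundles $T_0,\ldots,T_t$ and exact sequences
\[
0\longrightarrow T'_l\longrightarrow T_l\longrightarrow\cl_l\longrightarrow0,\qquad T'_l\in\add(T_0\oplus\cdots\oplus T_{l-1}),
\]
such that $\Ext^1(T_l,\cl_k)=0$ for all $k$.

Assume that $T_0,\ldots,T_{l-1}$ are given, and let $T_{<l}$ be their direct sum. Then $\Ext^1(T_{<l},T_{<l})=0$. The $R$-module $\Ext^1(\cl_l,T_{<l})$ is finitely generated. Let $T_l$ be the extension defined by a finite set of generators; for $l=0$ this means $T_0=\co_Y$. Then $\Ext^1(T_l,T_{<l})=0$. Since $\Ext^2$ vanishes, we get $\Ext^1(T_l,\cl_k)=0$ for $k<l$.

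For $k\geq l$ we use induction on $k$. The case $k=l=0$ is the equality $H^1(Y,\co_Y)=0$. For $k\geq1$ there is an exact sequence
\[
0\longrightarrow\cl_{k'}\longrightarrow\cl_k\longrightarrow\mathcal Q_k\longrightarrow0,
\]
where $\mathcal Q_k$ is the pull-back of $\co_{C_k}(D_k)$. By \eqref{eq:curve}, $\Ext^1(\cl_i,\mathcal Q_k)=0$ for $i\leq k$. The bundle $T_l$ is an iterated extension of $\cl_0,\ldots,\cl_l$, so $\Ext^1(T_l,\mathcal Q_k)=0$. We already know that $\Ext^1(T_l,\cl_{k'})=0$. Hence $\Ext^1(T_l,\cl_k)=0$.

\smallskip
\emph{Step 3.} The bundle $T=T_0\oplus\cdots\oplus T_t$ generates $\per(Y)$ and has no higher self-extensions. So $A=\End_Y(T)$ is a regular $R$-algebra \cite[Theorem~7.6]{HVdB}. The summand $T_0=\co_Y$ gives an idempotent $e$ with $eAe=R$. Choose a line bundle $\mathcal N$ on $Y$ such that $T\ten\mathcal N$ is globally generated, and put $M=H^0(Y,T\ten\mathcal N)$. Then $T\ten\mathcal N$ is the quotient of $\pi^*M$ by its torsion subsheaf. So every endomorphism of $M$ comes from a unique endomorphism of $T$, and $A=\End_R(M)$ is an NCR.
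\end{proof}

By \cite[Theorem~1.2]{KY}, the singularity category of every such cone with rational singularities is therefore, up to direct summands, of the form $\per(B)/\cd_{fg}(B)$ for a non-positive dg algebra $B$.

\end{document}
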